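\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{On the existence of $v_2$-self maps of linear period on $M(i,j)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M(i,j)$ be the cofiber of a $v_1^j$-self map of the mod $p^i$ Moore spectrum. At the prime $2$, the complexes $M(1,4)$ and $M(3,8)$ are known to admit $v_2^{32}$-self maps. We prove that for every $p$ and $i$, and all large admissible $j$, the complex $M(i,j)$ admits a $v_2^t$-self map with $t$ at most an explicit constant times $j$. For a positive proportion of these $j$, the exponent is minimal if $p$ is odd, and at most twice the minimum if $p=2$ and $i\ge 2$. The construction works at all heights. It implies that the average $p$-rank of the first $n$ stable stems grows at least like $\log n$.
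\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime. The Periodicity Theorem \cite{DHS}, \cite{HS} allows one to kill powers of $p, v_1, v_2, \ldots$ in turn, starting from the sphere. The first three steps are cofiber sequences
\begin{gather*}
S \xrightarrow{p^i} S \rightarrow M(i), \\
\Sigma^{j\abs{v_1}} M(i) \xrightarrow{v_1^j} M(i) \rightarrow M(i,j), \\
\Sigma^{t\abs{v_2}} M(i,j) \xrightarrow{v_2^t} M(i,j) \rightarrow M(i,j,t).
\end{gather*}
The last map generates periodic families in $\pi_*S$, and these are denser when $t$ is smaller. The Periodicity Theorem gives no estimate for $t$. We write $\per(i,j)$ for the least $t>0$ such that $M(i,j)$ has a $v_2^t$-self map.

Here is a summary of earlier work. At $p=2$, Behrens, Hill, Hopkins and Mahowald proved that $\per(1,4)=32$ \cite{BHHM}. Self-maps with the same exponent were later constructed on $A_1$ \cite{BEM} and on $M(3,8)$ \cite{BMQ}. Each of these results rests on a large $\Ext$ computation for the complex in question. At $p=3$ there are $v_2^9$-self maps on $M(1,1)$ \cite{BP} and on $M(1,8)$ \cite{BS}. For $p \ge 5$ one has $\per(1,1)=1$ \cite{Smith}. At these primes Oka \cite{Oka1}, \cite{Oka2} used ring structures on generalized Moore spectra to show that $\beta_{sp^n/j}$ survives the Adams-Novikov spectral sequence for $s\ge 2$ and $j \le 2^{n-1}p$. This is a vanishing fraction of the algebraically possible range, which has size about $p^n$. Much larger families for $p\ge5$ are asserted in \cite{Lin}, although the later paper \cite{HW} lists cases with $n=2$ as open.

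We shall treat all of the complexes $M(i,j)$ with $j$ large at once. For each $i$ we fix a $v_1^{j_0}$-self map of $M(i)$, as explained in Section~\ref{sec:Moore}. When $i=1$ we take $j_0=4$ for $p=2$ and $j_0=1$ for $p$ odd. Positive multiples $j$ of $j_0$ are called \emph{admissible}, and $M(i,j)$ is the cofiber of the corresponding iterate. Our main result is the following.

\begin{thm}\label{thm:main}
Fix $i \ge 1$ and $\epsilon>0$. Put $e=i$, except that $e=2$ if $p^i=2$. For all sufficiently large $m$, and all admissible
$$ j \le (1-\epsilon)(p-1)p^m, $$
there is a self-map
$$ v: \Sigma^{p^{m+e}\abs{v_2}} M(i,j) \rightarrow M(i,j) $$
which induces multiplication by $v_2^{p^{m+e}}$ on $BP$-homology.
\end{thm}

For example, at the prime $2$ the complex $M(1,2^n,2^{n+3})$ exists for all large $n$. The complex $M(1,4,32)$ of \cite{BHHM} has this form with $n=2$. The exponents in Theorem~\ref{thm:main} are minimal, or nearly so.

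\begin{cor}\label{cor:two}
Let $p=2$, and fix $i$ and $\epsilon$. The following hold for all sufficiently large admissible $j$.
\begin{enumerate}
\item $(\frac13-\epsilon)2^ij \le \per(i,j) \le (2+\epsilon)2^ej$.
\item If $i\ge2$ and $(\frac34+\epsilon)2^m \le j \le (1-\epsilon)2^m$, then $\per(i,j)$ is $2^{m+i-1}$ or $2^{m+i}$.
\item If $i \ge 2$ and $(3+\epsilon)2^m \le j \le (6-\epsilon)2^m$, then the least $2$-adic valuation of the exponent of a $v_2$-self map of $M(i,j)$ is $m+i+1$ or $m+i+2$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:odd}
Let $p$ be odd, and fix $i$ and $\epsilon$. If $m$ is sufficiently large, $j$ is admissible, and
$$ (1+\epsilon)(p+1)p^{m-1} \le j \le (1-\epsilon)(p-1)p^m, $$
then $\per(i,j)=p^{m+i}$.
\end{cor}

The self-maps realize a positive proportion of the divided $\beta$-family at every prime.

\begin{cor}\label{cor:beta}
\leavevmode
\begin{enumerate}
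\item For $i$, $j$ and $m$ as in Theorem~\ref{thm:main}, and every $s\ge1$, the class $\beta_{sp^{m+i}/j,i}$ is a permanent cycle in the Adams-Novikov spectral sequence.
\item There is a constant $c>0$ such that, for all large $n$,
$$ \frac1n\sum_{k=1}^n \dim_{\FF_p}(\pi_kS \otimes \FF_p) \ge c\log n. $$
\end{enumerate}
\end{cor}

Burklund \cite{Burklund} posed the problem of finding families of unbounded average size in the stable stems. The best lower bound we are aware of has order $\log\log n$, and was announced in connection with the disproof of the telescope conjecture \cite{BHLS}.

Nothing in the proof is special to height $2$.

\begin{thm}\label{thm:heights}
Let $X$ be a finite complex of type $h\ge1$ whose identity map is killed by $p^e$. Every $v_h$-self map of $X$ has an iterate $w$, of degree $j_0\abs{v_h}$ say, with the following property. Given $\epsilon>0$, for all sufficiently large $m$ and all $k$ with $kj_0 \le (1-\epsilon)(p-1)p^m$, the cofiber of $w^k$ has a self-map which induces multiplication by $v_{h+1}^{p^{m+e}}$ on $BP$-homology.
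\end{thm}

Applied to the self-map of \cite{BHHM}, this produces $2$-local complexes $M(1,4,t,2^{m+4})$ for large $m$ and all $t \le (1-\epsilon)2^m$ divisible by a fixed integer.

\begin{rmk}
We do not determine how large $m$ must be, since the proof uses a form of the Nilpotence Theorem which comes with no explicit rate. In particular we do not reprove the theorems of \cite{BHHM} and \cite{BMQ}. We also do not know which alternative holds in parts (2) and (3) of Corollary~\ref{cor:two}.
\end{rmk}

\begin{rmk}
As in \cite{HS} and \cite{BHHM}, we take powers of $v_2$ until all possible differentials land above a vanishing line. The Leibniz rule gains one page for each $p$th power. The new point is that, in a spectral sequence coming from an $\EE_2$-algebra, each $p$th power \emph{multiplies} the number of pages by $p$, provided that we work modulo $p^e$. For $\FF_p$-algebras, statements of this kind go back to Kudo's transgression theorem. Ours holds over the sphere, and needs no product on any Moore spectrum. It was suggested by Barratt's use of binomial coefficients \cite{Barratt} and by Mahowald's use of double loop spaces \cite{Mahowald}.
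\end{rmk}

\subsection*{Organization of the paper}

Section~\ref{sec:Moore} specifies the complexes $M(i,j)$, and reduces the existence of a self-map to the vanishing of one homotopy class.

Section~\ref{sec:Adams} makes the $E$-based Adams filtration coherently multiplicative, for a ring spectrum $E$ which need not be commutative.

Section~\ref{sec:cobar} computes the cohomology of certain truncations of the Amitsur complex of a polynomial ring.

Section~\ref{sec:universal} shows that this complex is the homology of a universal filtered $\EE_2$-algebra.

Section~\ref{sec:powers} uses the universal algebra to show that the obstruction class has large $E$-filtration.

Section~\ref{sec:vanishing} compares $E$-filtration with Adams-Novikov filtration.

Section~\ref{sec:lower} gives the algebraic lower bounds for $\per(i,j)$.

Section~\ref{sec:proof} proves the theorems and corollaries stated above.

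\subsection*{Conventions}

All spectra and abelian groups are $p$-local, so $\ZZ$ means $\ZZ_{(p)}$. We use $\infty$-categories as in \cite{HA}. We regard $BP$ as a multiplicative retract of $MU$, and put $v_0=p$. The pinch map of a Moore spectrum is denoted by $q$.

A \emph{weak ring spectrum} is a spectrum $E$ with a product which has a two-sided unit up to homotopy. We write $\br{E}$ for the fiber of the unit, $\br{E}^k$ for its $k$th smash power, and $S/\br{E}^k$ for the cofiber of $\br{E}^k \to S$. A class in $\pi_*Z$ has \emph{$E$-filtration at least $k$} if it maps to zero in $\pi_*(S/\br{E}^k \wedge Z)$.

\section{Generalized Moore spectra}\label{sec:Moore}

We write $X/w^k$ for the cofiber of the $k$th iterate of a self-map $w$ of $X$. The first lemma is a well-known consequence of \cite{HS}.

\begin{lem}\label{lem:HS}
Let $h\ge1$, and let $X$ be a finite complex of type at least $h$.
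\begin{enumerate}
\item The elements $v_0,\ldots,v_{h-1}$ are nilpotent in the ring $MU_*(X\wedge DX)$.
\item If $w$ is a $v_h$-self map of $X$ of degree $j_0\abs{v_h}$, then $w^k=v_h^{kj_0}$ in this ring for all sufficiently divisible $k$.
\end{enumerate}
\end{lem}

\begin{proof}
An element in the homotopy of a ring spectrum is nilpotent if its $K(n)$-Hurewicz image is nilpotent for all $0\le n\le\infty$ \cite[Thm.~3]{HS}. For $MU\wedge X\wedge DX$ only $n\ge h$ need be considered. The Hurewicz image of $v_l$ in $K(n)_*MU$ is $0$ for $l<n$ and $v_n$ for $l=n$. This proves (1).

After passing to an iterate, we may assume that $w$ induces $v_h^{j_0}$ on $K(h)_*X$. The same criterion then shows that $w-v_h^{j_0}$ is nilpotent. Since $v_h$ is central and $p$ is nilpotent, the binomial theorem gives $w^{k}=v_h^{kj_0}$ when $k$ is a large power of $p$.
\end{proof}

The identity of a spectrum $X$ is killed by $p^e$ if and only if the inclusion $X \to M(e)\wedge X$ has a retraction $\mu$. Call a self-map $w$ of $X$ \emph{linear} if $w\mu=\mu(1\wedge w)$ for some such $\mu$.

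\begin{lem}\label{lem:linear}
Let $X$ be a finite complex whose identity is killed by $p^e$.
\begin{enumerate}
\item If $w$ is linear, then $p^e$ kills the identity of $X/w^k$ for every $k$.
\item Every $v_h$-self map of $X$ has a linear iterate.
\item For $p$ odd and $e=1$, the spectrum $M(1)$ has a linear self-map inducing $v_1$ on $BP$-homology. For $p=2$ and $e=2$, it has one inducing $v_1^4$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\mu$ extends to a map of cofiber sequences, with third component $M(e)\wedge X/w^k \to X/w^k$. The restriction of this component to $X/w^k$ is an equivalence by the five lemma.

(2) A map of finite complexes commutes with suitable iterates of any $v_h$-self maps of its source and target \cite[Cor.~3.8]{HS}. Apply this to $\mu$.

(3) For $p$ odd, let $w$ be the Adams map. The difference $w\mu-\mu(1\wedge w)$ vanishes on $S\wedge M(1)$. It therefore comes from $[\Sigma^{2p-1}M(1),M(1)]$, which is zero.

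For $p=2$, choose any $\mu$, choose $\alpha\in\pi_8M(2)$ with $q\alpha=4\sigma$, and put $w=\mu(\alpha\wedge1)$. The $e$-invariant of $4\sigma$ has order $4$ \cite{Adams}. Hence the Hurewicz image of $\alpha$ in $BP_*/4$ is a primitive which is non-zero mod $2$, and $w$ induces $v_1^4$. Let $T$ be the twist map of $M(2)\wedge M(2)$. The map
$$ g=\mu(1\wedge\mu)((1-T)\wedge1): M(2)\wedge M(2)\wedge M(1)\to M(1) $$
vanishes on $S\wedge M(2)\wedge M(1)$, so $g=g'(q\wedge1\wedge1)$ for some $g'$. As $4$ kills the identity of $M(1)$, we get
$$ w\mu-\mu(1\wedge w)=g(\alpha\wedge1\wedge1)=g'(4\sigma\wedge1\wedge1)=0. \qedhere $$
\end{proof}

With $e$ as in Theorem~\ref{thm:main}, the identity of $M(i)$ is killed by $p^e$. By the two lemmas, $M(i)$ has a linear self-map $w$ inducing some power $v_1^{j_0}$ on $BP$-homology. Fix any such map, with $j_0$ as in Lemma~\ref{lem:linear}(3) if $i=1$, and put $M(i,kj_0)=M(i)/w^k$. Then $p^e$ kills the identity of $M(i,j)$, and $BP_*M(i,j)=BP_*/(p^i,v_1^j)$.

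Let $\partial: \pi_dMU\to\pi_{d-1}\br{MU}$ be the boundary map.

\begin{lem}\label{lem:obstruction}
Let $g:W\to Y$ be a map of finite complexes, and let $\xi\in BP_d$. If
$$ \partial\xi\wedge g\in\pi_{d-1}(\br{MU}\wedge Y\wedge DW) $$
is zero, then there is a map $f:\Sigma^dW\to Y$ with Hurewicz image $\xi g$ in $BP_*(Y\wedge DW)$. In particular $f_*=\xi g_*$ on $BP$-homology and on Morava $K$-theory.
\end{lem}

\begin{proof}
By exactness, $\xi\wedge g\in\pi_d(MU\wedge Y\wedge DW)$ comes from $\pi_d(Y\wedge DW)$. Now project from $MU$ to $BP$.
\end{proof}

\section{Multiplicative Adams filtrations}\label{sec:Adams}

Let $\Fil$ be the category of filtered spectra $F^0\leftarrow F^1\leftarrow\cdots$, with the Day convolution product. We write $\gr^k=F^k/F^{k+1}$. The Whitehead tower is a lax symmetric monoidal functor $\tau_{\ge*}:\Sp\to\Fil$. For a spectrum $A$ equipped with a map $S\to A$, define
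$$ \Gamma_A(Y)=\lim_{[s]\in\Delta_{\mathrm{inj}}}\tau_{\ge*}(A^{\wedge s+1}\wedge Y)\in\Fil. $$
There is a coaugmentation $\gamma:\tau_{\ge*}Y\to\Gamma_A(Y)$. We have $\lim_kF^k\Gamma_A(Y)=0$ and
\begin{equation}\label{eq:gr}
\pi_{k-s}\gr^k\Gamma_A(Y)=H^s(\pi_k(A^{\wedge\bullet+1}\wedge Y)).
\end{equation}
Thus $\gr^0\Gamma_A(Y)$ has no homotopy in positive degrees, and its $\pi_0$ is the equalizer of the two maps $\pi_0(A\wedge Y)\to\pi_0(A\wedge A\wedge Y)$.

This model of the Adams spectral sequence is taken from \cite{GIKR}. The next proposition is a variant of the monoidality of synthetic spectra \cite{Pstragowski}, \cite{BurklundMoore}. We give a direct proof, since the spectra we need are not homotopy commutative at $p=2$.

\begin{prop}\label{prop:lax}
Let $E$ be a weak ring spectrum with countable homotopy groups. Then $\Gamma_E$ has a lax symmetric monoidal structure for which $\gamma$ is a monoidal transformation.
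\end{prop}

\begin{proof}
Let $\mc{E}$ be the full subcategory of spectra under $S$ consisting of those which have countable homotopy groups and admit a map to $E$ under $S$. It is essentially small, contains $S$, and is closed under smash products. The functor $(A,Y)\mapsto A^{\wedge\bullet+1}\wedge Y$ is symmetric monoidal, so $(A,Y)\mapsto\Gamma_A(Y)$ is a lax symmetric monoidal functor $\mc{E}\times\Sp\to\Fil$. Equivalently, it is a lax symmetric monoidal functor from $\Sp$ to $\mathrm{Fun}(\mc{E},\Fil)$ with its Day convolution \cite[\S2.2.6]{HA}. The colimit functor is symmetric monoidal for Day convolution. Hence
$$ Y\mapsto\colim_{A\in\mc{E}}\Gamma_A(Y) $$
is lax symmetric monoidal. As $\mc{E}$ has an initial object, the coaugmentations give a monoidal transformation from $\tau_{\ge*}$ to this functor. It remains to identify the colimit with $\Gamma_E(Y)$.

Let $\mc{E}_0\subset\mc{E}$ be the full subcategory of objects which admit a weak ring structure with the given unit, and which receive a map from $E$ under $S$. For $A\in\mc{E}$, the category of objects of $\mc{E}_0$ under $A$ is non-empty and has binary products, so it is weakly contractible. Thus $\mc{E}_0$ is cofinal, and taking $A=S$ shows that it is weakly contractible. It now suffices to show that every map $A\to A'$ in $\mc{E}_0$ induces an equivalence $\Gamma_A(Y)\to\Gamma_{A'}(Y)$.

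Call $I$ injective if $I\to A\wedge I$ has a retraction $r$. This condition is the same for all $A\in\mc{E}_0$, and each $A\wedge Z$ satisfies it. Consider the complex
$$ 0\to Y\xrightarrow{d}A\wedge Y\xrightarrow{d}A\wedge A\wedge Y\xrightarrow{d}\cdots $$
in the homotopy category, where $d$ is the alternating sum of the cofaces. It becomes exact after applying $[-,I]$ for $I$ injective, because $\varphi d=0$ implies $\varphi=r(1\wedge\varphi)d$. By the comparison theorem for injective resolutions, $A\to A'$ induces a chain homotopy equivalence of these complexes. So $\Gamma_A(Y)\to\Gamma_{A'}(Y)$ is an equivalence on each $\gr^k$, by (\ref{eq:gr}). Both filtrations are complete, and the result follows.
\end{proof}

We also need to return from $\Gamma_E$ to the usual Adams tower.

\begin{lem}\label{lem:rho}
Let $V$ be a finite complex with cells in dimensions $\le0$. There is a homomorphism
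$$ \rho:[V,F^0\Gamma_E(Y)/F^{N+1}]\to[V,S/\br{E}^{N+1}\wedge Y], $$
natural in $Y$, such that for $f:V\to\tau_{\ge0}Y$ the class $\rho(\gamma f)$ is the image of $f$ under $\tau_{\ge0}Y\to Y\to S/\br{E}^{N+1}\wedge Y$.
\end{lem}

\begin{proof}
Let $\mc{P}$ be the poset of non-empty subsets $J\subset\{0,\ldots,N\}$, and put $Y_J=E^{\wedge J}\wedge Y$. The total fiber of the $(N+1)$-fold smash power of $S\to E$ is $\br{E}^{N+1}$, so $\lim_{\mc{P}}Y_J=S/\br{E}^{N+1}\wedge Y$. Restriction along $\mc{P}\to\Delta_{\mathrm{inj}}$ gives the first of the natural maps
$$ F^0\Gamma_E(Y)/F^{N+1}\to\lim_{\mc{P}}\tau_{[0,N]}Y_J\leftarrow\lim_{\mc{P}}\tau_{\ge0}Y_J\to\lim_{\mc{P}}Y_J. $$
All three are maps under $\tau_{\ge0}Y$. The nerve of $\mc{P}$ has dimension $N$, so the fiber $\lim_{\mc{P}}\tau_{\ge N+1}Y_J$ of the middle map is $1$-connective. The middle map is therefore an isomorphism on $[V,-]$.
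\end{proof}

\section{Cobar computations}\label{sec:cobar}

Consider the Amitsur complex of $\ZZ\to\ZZ[z]$, which is the cosimplicial ring
$$ C^s=\ZZ[z_0,\ldots,z_s]. $$
Grade it by polynomial degree, which we call \emph{weight}. Filter it by the powers of the ideal generated by the differences $z_l-z_{l-1}$. Let $C$ be the totalization, formed in each weight and filtration, and let $C(t)$ be its part of weight $t$. Then $C$ is an $\EE_\infty$-algebra in graded filtered $\ZZ$-modules, and
\begin{equation}\label{eq:C}
\gr^0C=\ZZ[z],\qquad F^0C(t)=0\ \text{ for } t>0,\qquad F^kC(t)=0\ \text{ for } k>t.
\end{equation}
The second equation holds because $\ZZ\to\ZZ[z]$ has a retraction.

The graded pieces $\gr^kC(t)$ have cohomology in degrees up to $k$. For suitable truncations, nearly all of it cancels.

\begin{prop}\label{prop:cobar}
Let $N=(p-1)p^m$, let $e\ge1$, and let $t$ be a positive multiple of $p^{m+e}$.
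\begin{enumerate}
\item $H^s(F^1C(t)/F^{N+1})=0$ for $s\ge2$.
\item The coboundary of $z^t\in H^0(\gr^0C(t))$ is divisible by $p^e$ in $H^1(F^1C(t)/F^{N+1})$.
\end{enumerate}
\end{prop}

\begin{proof}
The complexes in question are finitely generated and free in each degree. The coboundary in (2) is represented by
$$ z_1^t-z_0^t\equiv\sum_{k=1}^N\binom tk z_0^{t-k}(z_1-z_0)^k. $$
Each coefficient $\binom tk=\frac tk\binom{t-1}{k-1}$ is divisible by $p^e$, because $k<p^{m+1}$. The quotient by $p^e$ is again a cocycle, since there is no torsion. This proves (2).

For (1) it is enough, by Nakayama's lemma, to work mod $p$. We may also replace $F^1$ by $F^0$, as $\gr^0C(t)$ has cohomology only in degree $0$.

Write a polynomial of weight $t$ as $z_0^tf(T_1,\ldots,T_s)$, where $T_l=z_l/z_{l-1}$. This gives an isomorphism
$$ (F^0C^s(t)/F^{N+1})\otimes\FF_p\cong\FF_p[T_1^{\pm1},\ldots,T_s^{\pm1}]/I^{N+1}, $$
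where $I$ is the augmentation ideal. Indeed $t\ge N$, so the monomials of degree at most $N$ in the elements $z_l/z_0-1$ give a basis of each side. The cofaces become those of the cobar complex of the Hopf algebra $\FF_p[T^{\pm1}]$, except that $d^0$ is multiplied by $T_1^t$. This factor is $1$ modulo $I^{N+1}$, since $p^{m+1}$ divides $t$.

We now dualize. The dual of $\FF_p[T^{\pm1}]/(T-1)^{k+1}$ is the space $F_kR$ of functions from the integers to $\FF_p$ spanned by $n\mapsto\binom nl$ for $l\le k$. The union $R$ is an increasingly filtered algebra under pointwise multiplication, augmented by evaluation at $0$. The dual of our complex is $F_NB(R)$, where $B(R)$ is the bar complex with its tensor product filtration.

Let $\sigma_r$ be the function $\binom n{p^r}$, which is the $r$th $p$-adic digit of $n$. Lucas's theorem gives an isomorphism of filtered algebras
$$ R\cong\bigotimes_{r\ge0}R_r,\qquad R_r=\FF_p[\sigma_r]/(\sigma_r^p-\sigma_r), $$
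where $\sigma_r^l$ has filtration $lp^r$ for $l<p$. The factors with $r>m$ do not contribute to $F_N$. By the Eilenberg-Zilber theorem we may thus replace $B(R)$ by $\bigotimes_{r\le m}B(R_r)$.

The $R_r$-module $\FF_p$ has a free resolution with generators $g_0,g_1,\ldots$ and differentials
$$ g_{2l+1}\mapsto\sigma_rg_{2l},\qquad g_{2l+2}\mapsto(\sigma_r^{p-1}-1)g_{2l+1}. $$
Give $g_{2l}$ filtration $lp^{r+1}$, and give $g_{2l+1}$ filtration $lp^{r+1}+p^r$. The associated graded complex is the usual resolution over $\FF_p[\sigma_r]/(\sigma_r^p)$. Our resolution is therefore exact in each filtration, and so it is filtered homotopy equivalent to the bar resolution. It follows that there is a filtered homotopy equivalence
$$ B(R_r)\simeq\FF_p\{g_0\}\oplus\bigoplus_{l\ge0}D_{r,l}, $$
where $D_{r,l}$ is the acyclic complex $g_{2l+2}\mapsto-g_{2l+1}$.

Expand the tensor product over $r\le m$. Apart from $\FF_p$ in degree $0$, each summand has the form $D_{r,l}\otimes D'$, where $D'$ is a possibly empty tensor product of complexes $D_{r',l'}$ with $r'>r$. The filtration of $D'$ jumps only at multiples of $p^{r+1}$. If $r<m$ then $N$ is such a multiple, and so
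$$ F_N(D_{r,l}\otimes D')=D_{r,l}\otimes F_{N-(l+1)p^{r+1}}D'. $$
This complex is acyclic. If $r=m$, the only generator of filtration at most $N$ is $g_1$. Thus $F_NB(R)$ has homology only in degrees $0$ and $1$.
\end{proof}

\begin{lem}\label{lem:bar}
The two-fold bar construction of the augmented algebra $\gr\,C=\bigoplus_k\gr^kC$ is concentrated in filtrations $0$ and $1$.
\end{lem}

\begin{proof}
We have $\gr\,C=\ZZ[z]\otimes D$, where $z$ has filtration $0$ and $D$ is the cobar complex of the Hopf algebra $\ZZ[y]$. Here $y$ is primitive, of weight $1$ and filtration $1$.

Let $L$ be a $\ZZ$-free $\ZZ[y]$-comodule in non-negative weights, with cobar complex $\Omega(L)$. Projection to cosimplicial degree $0$ gives a map $\ZZ\otimes_D\Omega(L)\to L$, where the tensor product is derived. This is an equivalence if the coaction is trivial. Filtering $L$ by weight shows that it is always an equivalence. For $L=\ZZ[y]$ it is a map of algebras, and $\Omega(L)\simeq\ZZ$. So the bar construction of $D$ is the polynomial ring $\ZZ[y]$. The two-fold bar construction of $D$ is then exterior on one class of filtration $1$, while that of $\ZZ[z]$ lies in filtration $0$.
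\end{proof}

\section{The universal example}\label{sec:universal}

In this section and the next, an \emph{algebra} is a non-unital $\EE_2$-algebra graded by positive weights. We regard a non-negatively graded unital $\EE_2$-algebra as an algebra by discarding weight $0$.

Let $Q$ be the functor of derived indecomposables, which is left adjoint to the trivial algebra functor. We use three standard facts (see \cite{Francis} and \cite{GKRW}).
\begin{enumerate}
\item[(Q1)] $Q$ commutes with colimit-preserving symmetric monoidal functors, such as $F^0$, $\gr^0$, $\gr$ and $H\ZZ\wedge-$.
\item[(Q2)] $\Sigma^2QA$ is the reduced two-fold bar construction of the unitalization of $A$.
\item[(Q3)] If $f$ is an equivalence in weights less than $t$, then $f$ and $Qf$ have the same cofiber in weight $t$.
\end{enumerate}
Facts (Q1) and (Q3) can be read off from the monadic bar resolution, and (Q2) is \cite[Thm.~13.7]{GKRW}. By (Q3), the functor $Q$ detects equivalences.

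Let $P=S[z]$ be the spherical monoid ring of the natural numbers, so that $P(t)=S$. The second part of the following lemma is the even cell argument of \cite{Rotation} and \cite{HahnWilson}.

\begin{lem}\label{lem:P}
Let $A$ be an algebra in spectra. Evaluation at $z$ sends homotopy classes of algebra maps $P\to A$ to $\pi_0A(1)$.
\begin{enumerate}
\item If $A$ has no homotopy in positive degrees, this function is bijective.
\item If $A$ has no homotopy in odd degrees, it is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
As $P$ is connective, in (1) we may replace $A$ by $\tau_{\ge0}A$, which is an ordinary commutative ring. The claim follows because $\pi_0P=\ZZ[z]$.

The two-fold bar construction of $\ZZ[z]$ is a divided power algebra on a class of degree $2$ and weight $1$. Hence $QP(t)\simeq S^{2t-2}$. By (Q3) and induction on weight, $P$ is obtained from the free algebra on $z$ by attaching one $\EE_2$-cell of dimension $2t-2$ in each weight $t\ge2$. The obstructions in (2) thus lie in odd homotopy groups.
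\end{proof}

The functor $\gr^0$ from filtered algebras to algebras preserves limits and sifted colimits, so it has a left adjoint $\Lambda$. This is an $\EE_2$ version of Antieau's definition of infinitesimal cohomology \cite{AntieauI}, \cite{AntieauIII}. Our universal example is
$$ U=\Lambda P. $$
For an algebra $A$, write $A^\flat$ for the filtered algebra $A\leftarrow0\leftarrow\cdots$. The functor $(-)^\flat$ is both left adjoint to $F^0$ and right adjoint to $\gr^0$.

\begin{lem}\label{lem:U}
The unit $P\to\gr^0U$ is an equivalence. We have $F^0U=0$, and $F^kQU=0$ for $k\ge2$. Each spectrum $F^kU(t)$ is bounded below.
\end{lem}

\begin{proof}
The right adjoint of $\gr^0$ is fully faithful, and hence so is its left adjoint. This is the first claim. The right adjoint of $F^0\Lambda$ sends an algebra to $\gr^0$ of its constant filtration, which is zero. So $F^0U=0$.

The left adjoint of $\gr^0:\Fil\to\Sp$ is
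$$ \Lambda_0Z=(0\leftarrow\Sigma^{-1}Z\leftarrow0\leftarrow\cdots). $$
The functor $\gr^0$ commutes with trivial algebras. Passing to left adjoints gives $QU=\Lambda_0QP$, which vanishes in filtrations $\ge2$. Similarly, $\Lambda$ takes the free algebra on $Z$ to the free algebra on $\Lambda_0Z$. If $Z$ is connective, the latter is $(-t)$-connective in weight $t$, in every filtration. Since $P$ is a geometric realization of free algebras on connective spectra, the same holds for $U$.
\end{proof}

The Hurewicz map $P\to\ZZ[z]=\gr^0C$ is adjoint to a map $U\to C$.

\begin{prop}\label{prop:homology}
The induced map $H\ZZ\wedge U\to C$ is an equivalence of filtered algebras.
\end{prop}

\begin{proof}
It suffices to check this after applying $Q$, taken over $\ZZ$. By Lemma~\ref{lem:U} and (\ref{eq:C}), the map is an equivalence on $\gr^0$ and on $F^0$. By (Q1) the same is true of the map on indecomposables, which is therefore also an equivalence on $F^1$.

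It remains to show that $F^kQC=0$ for $k\ge2$. Lemma~\ref{lem:bar} and (Q2) give $\gr^kQC=0$ for $k\ge2$. The last condition in (\ref{eq:C}) is preserved by tensor products and colimits, so $F^kQC(t)=0$ for $k>t$. Downward induction on $k$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:lift}
Let $N$, $e$ and $t$ be as in Proposition~\ref{prop:cobar}. The pinch map $q:\Sigma^{-1}M(e)\to S=\gr^0U(t)$ lifts to a map
$$ \lambda:\Sigma^{-1}M(e)\to F^0U(t)/F^{N+1}. $$
\end{cor}

\begin{proof}
The spectrum $K=F^1U(t)/F^{N+1}$ is bounded below. By Propositions~\ref{prop:homology} and \ref{prop:cobar}(1), its integral homology vanishes below degree $-1$. The Hurewicz theorem gives $\pi_{-1}K\cong H_{-1}K$. By Proposition~\ref{prop:cobar}(2), the connecting map $S\to\Sigma K$ is then divisible by $p^e$, so its composite with $q$ is null.
\end{proof}

\section{Adams differentials on $p$th powers}\label{sec:powers}

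\begin{thm}\label{thm:powers}
Let $E$ be a weak ring spectrum with countable homotopy groups, equipped with a map $MU\to E$ under $S$. Let $d>0$ be even, and suppose that $\xi\in\pi_dMU$ satisfies
$$ \xi\wedge1=1\wedge\xi\quad\text{in }\pi_d(E\wedge MU). $$
Let $N=(p-1)p^m$, let $e\ge1$, and let $t$ be a positive multiple of $p^{m+e}$. Then the image of $\partial(\xi^t)$ in
$$ \pi_{dt-1}(S/\br{E}^{N+1}\wedge\br{MU}) $$
is divisible by $p^e$.
\end{thm}

\begin{proof}
The free graded $\EE_1$-ring on a class of degree $-2$ and weight $1$ underlies a graded $\EE_2$-ring \cite[\S3.4]{Rotation}. Restricting to weights divisible by $d/2$, we obtain a graded $\EE_2$-ring $S[u]$ whose part of weight $t$ is $S^{-dt}$. Put $MU[u]=MU\wedge S[u]$. By Proposition~\ref{prop:lax}, applying $\Gamma_E$ in each weight gives filtered algebras $\Gamma_E(S[u])$ and $\Gamma_E(MU[u])$.

We construct a square of filtered algebras
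$$
\xymatrix{
U \ar[rr]^-{\phi} \ar[d] && \Gamma_E(S[u]) \ar[d] \\
P^\flat \ar[r]_-{\psi} & \tau_{\ge*}MU[u] \ar[r]_-{\gamma} & \Gamma_E(MU[u]).
}
$$
The left map is the projection to $\gr^0U=P$. The hypothesis implies that $\xi\wedge1=1\wedge\xi$ in $\pi_d(E\wedge E)$, so $\xi$ defines an element of $\pi_0\gr^0\Gamma_E(S^{-d})$. By Lemma~\ref{lem:P}(1) this element determines a map $P\to\gr^0\Gamma_E(S[u])$, and $\phi$ is its adjoint. By Lemma~\ref{lem:P}(2) there is a map $P\to\tau_{\ge0}MU[u]$ sending $z$ to $\xi u$, and $\psi$ is its adjoint.

The two composites in the square are adjoint to maps $P\to\gr^0\Gamma_E(MU[u])$. These send $z$ to $\xi\wedge1$ and to $1\wedge\xi$ respectively. By Lemma~\ref{lem:P}(1), the square commutes up to homotopy.

Take weight $t$, apply $F^0/F^{N+1}$, and precompose with the map $\lambda$ of Corollary~\ref{cor:lift}. We find that $\phi\lambda$ maps to $\gamma(\xi^tq)$. By Lemma~\ref{lem:rho}, the map $\rho(\phi\lambda)$ is then a lift to $S/\br{E}^{N+1}$ of the composite
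$$ \Sigma^{dt-1}M(e)\xrightarrow{q}S^{dt}\xrightarrow{\xi^t}MU\to S/\br{E}^{N+1}\wedge MU. $$
Consequently the image of $\partial(\xi^t)$ in $S/\br{E}^{N+1}\wedge\br{MU}$ becomes null after precomposition with $q$. This means that it is divisible by $p^e$.
\end{proof}

\section{Vanishing lines}\label{sec:vanishing}

We use the following form of the Nilpotence Theorem. It is due to Hopkins and Smith, and is proved in \cite[Prop.~3.28, Thm.~3.30]{Mathew}.

\begin{thm}\label{thm:curve}
There is a function $\nu$, with $\nu(n)/n\to0$, which has the following property. If $Z$ is any connective spectrum and $k<n$, then every element of $\pi_kZ$ of $MU$-filtration at least $\nu(n)$ is zero.
\end{thm}

To apply it we must convert $E$-filtration into $MU$-filtration. Fix $h,a\ge1$, and from now on let
$$ E=MU/v_0\wedge_{MU}\cdots\wedge_{MU}MU/v_{h-1}\wedge_{MU}MU/v_h^a. $$
The obstruction to a unital product on the $MU$-module $MU/y$ lies in $\pi_{2\abs{y}+1}MU/y$, which is zero for $y\ne0$. So $E$ is a weak ring spectrum, and each of $v_0,\ldots,v_{h-1},v_h^a$ acts on it by zero.

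Let $\ell(Y)$ be the least $k$ such that $\br{E}^k\wedge Y\to Y$ is null, or $\infty$ if there is none. This is the nilpotence exponent of \cite{Mathew}. Every element of $\pi_*Y$ of $E$-filtration at least $\ell(Y)$ is zero. We have $\ell(E)\le1$ and $\ell(Y\wedge Z)\le\ell(Y)$. The exponent does not increase on retracts, it is subadditive in cofiber sequences, and on a finite wedge it is the maximum over the summands.

\begin{lem}\label{lem:layers}
Suppose that $Y$ and $Y'$ have finite filtrations with $n$ and $n'$ layers. If $\ell(L\wedge L')\le c$ for all layers $L$ of $Y$ and $L'$ of $Y'$, then $\ell(Y\wedge Y')\le(n+n')c$. The same holds for $MU$-modules and $\wedge_{MU}$.
\end{lem}

\begin{proof}
The product filtration has $n+n'-1$ layers, each of which is a finite wedge of spectra $L\wedge L'$.
\end{proof}

\begin{prop}\label{prop:exponent}
Let $X$ be a finite complex of type $h$, with a $v_h$-self map $w$ of degree $j_0\abs{v_h}$. For every $\delta>0$ there is a constant $c_\delta>0$ such that, for all $k,s\ge1$,
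$$ \ell(S/\br{MU}^s\wedge X/w^k)\le(1+\delta)\frac{kj_0}{a}+c_\delta s. $$
\end{prop}

\begin{proof}
By Lemma~\ref{lem:HS}(1), there is an integer $b$ such that $MU\wedge X$ is an $MU$-module retract of $G\wedge X$, where
$$ G=MU/v_0^b\wedge_{MU}\cdots\wedge_{MU}MU/v_{h-1}^b. $$
The module $G$ has a filtration with $b^h$ layers, each a suspension of $MU/v_0\wedge_{MU}\cdots\wedge_{MU}MU/v_{h-1}$. The same argument, applied to the complex $X/w^r$ of type at least $h+1$, shows that $\ell(MU\wedge X/w^r)$ is finite for each $r$.

Choose a multiple $k_1$ of $a$ which satisfies the conclusion of Lemma~\ref{lem:HS}(2), and which is so large that $n_1=k_1j_0/a$ satisfies $b^h\le\delta n_1$. Then
$$ MU\wedge X/w^{k_1}\simeq MU/v_h^{an_1}\wedge X, $$
and this is a retract of $MU/v_h^{an_1}\wedge_{MU}G\wedge X$. The first factor has a filtration with $n_1$ layers, each a suspension of $MU/v_h^a$. By Lemma~\ref{lem:layers},
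$$ \ell(MU\wedge X/w^{k_1})\le n_1+b^h\le(1+\delta)n_1. $$

Write $k=nk_1+r$ with $0\le r<k_1$. The complex $X/w^{nk_1}$ has a filtration with $n$ layers, each a suspension of $X/w^{k_1}$. The spectrum $S/\br{MU}^s$ has a filtration with the $s$ layers $MU\wedge\br{MU}^l$. A second application of Lemma~\ref{lem:layers} gives
$$ \ell(S/\br{MU}^s\wedge X/w^{nk_1})\le(n+s)(1+\delta)n_1\le(1+\delta)\frac{kj_0}a+(1+\delta)n_1s. $$
Finally, $X/w^k$ is an extension of suspensions of $X/w^{nk_1}$ and $X/w^r$. The latter contributes at most $s\,\ell(MU\wedge X/w^r)$, and $r$ takes only finitely many values.
\end{proof}

\section{$v_2$-periodicity in $\Ext_{BP_*BP}$}\label{sec:lower}

This section is needed only for the statements about minimality. Its conclusion is implicit in the calculations of the Adams-Novikov $2$-line in \cite{MRW} and \cite{Shimomura}. We deduce it from the mod $p$ calculation, in a way which is uniform in $p$.

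Put $L=v_2^{-1}BP_*$ and $A_r=(p+1)p^{r-1}$. Let $a_0=1$ and $a_1=p$. For $r\ge2$ let $a_r=A_r$ if $p=2$, and $a_r=A_r-1$ if $p$ is odd.

\begin{thm}[Miller-Ravenel-Wilson {\cite[Thm.~5.3]{MRW}}]\label{thm:MRW}
There are homogeneous elements $x_r\in L$, congruent to $v_2^{p^r}$ mod $(p,v_1)$, such that the primitives of $L/(p,v_1^\infty)$ have the following $\FF_p$-basis: the elements $1/v_1^j$ for $j\ge1$, and the elements $x_r^s/v_1^j$ for $r\ge0$, integers $s$ prime to $p$, and $1\le j\le a_r$.
\end{thm}

\begin{lem}\label{lem:constants}
If $r\ge i$, then every primitive of degree $0$ in $L/(p^i,v_1^{A_r})$ is an integer.
\end{lem}

\begin{proof}
The ideal is invariant, as $p^{i-1}$ divides $A_r$. By induction on $i$ we may assume that $i=1$. Suppose that $v_1^{A_r-j}x_k^s$ has degree $0$, where $1\le j\le A_r$. Then $j=(p+1)(p^{r-1}+sp^k)$, which forces $s<0$ and $k<r-1$. So $j$ is a positive multiple of $(p+1)p^k$, and hence $j>a_k$. The lemma now follows from Theorem~\ref{thm:MRW}.
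\end{proof}

\begin{prop}\label{prop:lower}
Fix $i$, and let $r$ be sufficiently large. If $j\ge A_r+A_i$ and $M(i,j)$ has a $v_2^t$-self map, then $p^{r+i}$ divides $t$.
\end{prop}

\begin{proof}
The self-map acts on $BP_*/(p^i,v_1^j)$ by a primitive $\xi$, which is not nilpotent by \cite{DHS}. The primitives of $BP_*/(p,v_1)$ form the ring $\FF_p[v_2]$, so after scaling we have $\xi\equiv v_2^t$ mod $(p,v_1)$. Put $A=A_r$ and $b=A_i$. All calculations below take place over $L$, modulo $v_1^{A+b}$.

We show that $p^{r+k}$ divides $t$ for $1\le k\le i$, by induction on $k$. As $A+b>a_r$, Theorem~\ref{thm:MRW} shows that
\begin{equation}\label{eq:base}
\text{a mod $p$ primitive congruent to $v_2^n$ mod $(p,v_1)$ has $p^{r+1}\mid n$.}
\end{equation}
This settles $k=1$. Let $k\ge2$, and suppose that $t=sp^{r+k-1}$ with $s$ prime to $p$. The unit $y=x_r^s$ satisfies $\eta_Ry=y(1+p\alpha+\kappa)$, with $\kappa$ divisible by $v_1^{A-1}$. For large $r$ we have $\kappa^2=0$, and so
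\begin{equation}\label{eq:y}
\eta_R(y^{p^{k-1}})\equiv y^{p^{k-1}}(1+p^{k-1}\kappa)\pmod{p^k}.
\end{equation}

Thus $f=\xi y^{-p^{k-1}}$ is a primitive of degree $0$ mod $p^{k-1}$. By Lemma~\ref{lem:constants}, $f\equiv c+v_1^Af'$ mod $p^{k-1}$, where $c$ is an integer and $f'$ is primitive mod $(p^{k-1},v_1^b)$. For large $r$ the element $v_2^{p^{r-1}}$ is primitive mod $(p^i,v_1^b)$, and $v_2^{p^{r-1}}f'$ has degree $0$. Using the lemma again, we obtain an integer $c'$ with
$$ f\equiv c+c'v_1^Av_2^{-p^{r-1}}\pmod{p^{k-1}}. $$
The right side is a primitive unit mod $p^k$. Dividing $\xi$ by it, we may assume that $\xi\equiv y^{p^{k-1}}(1+p^{k-1}g)$ mod $p^k$, with $g$ of degree $0$.

Since $\xi$ is primitive, (\ref{eq:y}) gives $\eta_Rg\equiv g-\kappa$ mod $p$. In particular $g$ is primitive mod $(p,v_1^{A_{r-1}})$. By Lemma~\ref{lem:constants}, $g$ differs mod $p$ by an integer from an element $g'$ divisible by $v_1^{A_{r-1}}$. For large $r$ we have $g'\kappa=0$, and therefore
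$$ \eta_R(y(1+g'))\equiv y(1+\kappa)(1+g'-\kappa)\equiv y(1+g')\pmod p. $$
But $y(1+g')$ is congruent to $v_2^{sp^r}$ mod $(p,v_1)$. This contradicts (\ref{eq:base}).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

All of our existence statements follow from the next result.

\begin{thm}\label{thm:general}
Let $X$ be a finite complex of type $h\ge1$, with a $v_h$-self map $w$ of degree $j_0\abs{v_h}$. Let $\xi\in BP_d$, with $d>0$ even, be invariant modulo $(v_0,\ldots,v_{h-1},v_h^a)$. Fix $e\ge1$ and $\epsilon>0$. For all sufficiently large $m$, the following holds with $t=p^{m+e}$.

Let $Y=X/w^k$, where $kj_0\le(1-\epsilon)a(p-1)p^m$. Let $W$ be $S$ or $Y$, and let $g:W\to Y$ satisfy $p^eg=0$. Then there is a map $f:\Sigma^{dt}W\to Y$ with Hurewicz image $\xi^tg$ in $BP_*(Y\wedge DW)$.
\end{thm}

\begin{proof}
Put $N=(p-1)p^m$ and $Z=\br{MU}\wedge Y\wedge DW$. By Lemma~\ref{lem:obstruction}, we must show that
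$$ \theta=\partial(\xi^t)\wedge g\in\pi_{dt-1}Z $$
is zero.

Let $E$ be as in Section~\ref{sec:vanishing}. The invariance of $\xi$ implies that $\xi\wedge1=1\wedge\xi$ in $\pi_d(E\wedge MU)$. By Theorem~\ref{thm:powers}, the class $\partial(\xi^t)$ becomes divisible by $p^e$ after smashing with $S/\br{E}^{N+1}$. Since $p^eg=0$, the class $\theta$ has $E$-filtration at least $N+1$.

Apply Proposition~\ref{prop:exponent} with $\delta=\epsilon/2$, and put $s=\lfloor\epsilon N/2c_\delta\rfloor$. For large $m$ we have $s\ge1$ and
$$ \ell(S/\br{MU}^s\wedge Z)\le\ell(S/\br{MU}^s\wedge Y)\le\Bigl(1+\frac\epsilon2\Bigr)(1-\epsilon)N+\frac{\epsilon N}2\le N. $$
So $\theta$ maps to zero in $\pi_*(S/\br{MU}^s\wedge Z)$. That is, $\theta$ has $MU$-filtration at least $s$.

The integer $dt$ and the dimensions of the cells of $Y$ are bounded in absolute value by a constant times $N$. After a suspension, $\theta$ is therefore a class of degree less than $cN$ in a connective spectrum, where the integer $c$ does not depend on $m$ or $k$. As $s$ grows linearly with $N$, we have $s\ge\nu(cN)$ for large $m$. Theorem~\ref{thm:curve} gives $\theta=0$.
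\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:heights}]
By Lemma~\ref{lem:linear} we may take $w$ to be linear, and then $p^e$ kills the identity of every $X/w^k$. Apply Theorem~\ref{thm:general} to this identity map, with $a=1$ and $\xi=v_{h+1}$. Theorem~\ref{thm:main} is the case $X=M(i)$, with the map $w$ fixed in Section~\ref{sec:Moore}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:two} and \ref{cor:odd}]
For Corollary~\ref{cor:odd}, combine Theorem~\ref{thm:main} with the case $r=m$ of Proposition~\ref{prop:lower}. For Corollary~\ref{cor:two}(2), use $r=m-1$ instead.

The upper bound in Corollary~\ref{cor:two}(1) follows from Theorem~\ref{thm:main}, applied with a smaller $\epsilon$ and the least possible $m$. For the lower bound, take the largest $r$ with $A_r+A_i\le j$. Then $\per(i,j)\ge2^{r+i}>2^i(j-A_i)/3$.

The lower bound in Corollary~\ref{cor:two}(3) is the case $r=m+1$ of Proposition~\ref{prop:lower}. For the upper bound, choose $n$ so that $\xi=x_2v_2^{8n}$ lies in $BP_*$. This element is invariant mod $(2,v_1^6)$, and is congruent to $v_2^{8n+4}$ mod $(2,v_1)$. Theorem~\ref{thm:general}, with $a=6$, gives a $v_2$-self map of exponent $(8n+4)2^{m+i}$.
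\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:beta}]
Recall that $\beta_{t/j,i}$ is the image of the primitive $v_2^t\in BP_*/(p^i,v_1^j)$ under the two connecting homomorphisms. By the geometric boundary theorem \cite[Thm.~2.3.4]{Ravenel}, it is a permanent cycle if $v_2^t$ is the Hurewicz image of a class in $\pi_*M(i,j)$. In that case it detects the projection of this class to the top cell.

Restricting the iterates of $v$ to the bottom cell gives such classes for all multiples $t$ of $p^{m+e}$. This proves (1) unless $p^i=2$ and $s$ is odd. In that case, apply Theorem~\ref{thm:general} with $e=1$ to the inclusion of the bottom cell. This realizes $v_2^{2^{m+1}}$, and composing with the iterates of $v$ realizes its odd powers.

For (2) take $i=1$ and $\epsilon=1/2$. Consider the pairs $(t,j)$ with $t=sp^{m+e}$, where $m$ and $j$ are as in Theorem~\ref{thm:main}, $s$ is prime to $p$, and $t\abs{v_2}\le n$. Each large $m$ with $p^{m+e}\abs{v_2}\le n$ contributes at least $c_1n$ pairs, for a constant $c_1>0$. So for large $n$ there are at least $c_2n\log n$ pairs in all, with $c_2>0$. Each pair gives a class in a positive stem at most $n$. This class is killed by $p$, as it factors through the inclusion of the bottom cell of $M(1,j)$.

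The corresponding primitives $v_2^t/pv_1^j$ in $BP_*/(p^\infty,v_1^\infty)$ are linearly independent. The kernel of the connecting map
$$ \Ext^0_{BP_*BP}(BP_*,BP_*/(p^\infty,v_1^\infty))\to\Ext^2_{BP_*BP}(BP_*,BP_*) $$
is a quotient of the group of primitives of $v_1^{-1}BP_*/p^\infty$, which is cyclic in each non-zero degree \cite[\S4]{MRW}. So at most one dimension is lost in each stem. No differential hits the Adams-Novikov $2$-line in a positive stem. Our classes therefore span an $\FF_p$-vector space of dimension at least $c_2n\log n-n$ in $\bigoplus_{k=1}^n\pi_kS$. The rank of a finite abelian $p$-group is at least that of any subgroup, and (2) follows.
\end{proof}

\end{document}
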